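\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\1{\mathbf{1}}
\def\z{\mathbf{z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Dirichlet heat kernels for arbitrary spectral measures]{Dirichlet heat kernel estimates for stable-like processes with arbitrary spectral measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a symmetric pure jump process on $\R^d$ whose jump measure is a bounded measurable multiple, bounded away from zero, of an arbitrary non-degenerate symmetric $\alpha$-stable L\'evy measure. We obtain sharp two-sided estimates for the Dirichlet heat kernel of $X$ in every bounded $C^{1,\eta}$ open set, whatever its shape. The kernel is comparable to a finite sum of integrals over chains of jumps, which is explicit when $X$ is stable. In a class of Lipschitz sets that contains all bounded $C^1$ sets, chains of $O(\log\log(1/t))$ jumps determine the kernel up to a power of $\log(1/t)$. We show that such a loss does occur in a $C^{1,\mathrm{Dini}}$ domain, and that factorization through survival probabilities can fail in smooth sets.
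\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Sharp estimates for the heat kernel of a non-local operator with zero exterior condition go back to Chen, Kim and Song \cite{CKS}, who treated $\Delta^{\alpha/2}$ in $C^{1,1}$ open sets. In analogy with the theorem of Varopoulos \cite{V} for diffusions, Bogdan, Grzywny and Ryznar \cite{BGR} proved that for small times
\begin{equation}\label{e:fact}
p_D(t,x,y)\asymp \P_x(\tau_D>t)\,\P_y(\tau_D>t)\,p(t,x,y)
\end{equation}
in Lipschitz and, more generally, $\kappa$-fat open sets. This factorization is now known for many processes whose jump density is comparable to a radial function; see \cite{CKSV,Le} and the references there.

A general stable process need not have a jump density, and the Harnack inequality may fail for it \cite{BC,BS}. The basic example is the rectilinear process, whose coordinates are independent. For it, Chen, Hu and Zhao \cite{CHZ} proved the upper bound in \eqref{e:fact} in $C^{1,1}$ open sets. They proved the lower bound under a condition $(\mathbf H_\gamma)$, which asks that any two points be joined, well inside $D$, by changing each coordinate once. They also showed that the lower bound can fail in smooth convex domains. Kim and Wang \cite{KW} obtained such bounds, under the same condition, for axis-parallel jump kernels with H\"older coefficients. For other stable processes, the free density is studied in \cite{BS,W} and the boundary decay of solutions in \cite{FR,Gr,RS}. These works leave open the form of the Dirichlet heat kernel in a general smooth set, even for the rectilinear process.

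We answer this question in bounded sets, for all spectral measures and for measurable coefficients. Let $d\ge2$ and $\alpha\in(0,2)$. Let $\mu$ be a finite symmetric measure on $S^{d-1}$ whose support spans $\R^d$, and put
\[
\nu(A):=\int_{S^{d-1}}\int_0^\infty \1_A(\rho\theta)\,\rho^{-1-\alpha}\,d\rho\,\mu(d\theta).
\]
Let $a$ be a symmetric Borel function on $\R^d\times\R^d$ with $a_0^{-1}\le a\le a_0$. We study the process $X$ associated with the regular Dirichlet form
\[
\mathcal E(f,f):=\frac12\iint (f(x+z)-f(x))^2\,a(x,x+z)\,\nu(dz)\,dx,\qquad f\in H^{\alpha/2}(\R^d).
\]
For $a\equiv1$ this is an arbitrary non-degenerate symmetric $\alpha$-stable process, and we write $p^\mu(t,y-x)$ for its transition density.

For a bounded open set $D$, let $\tau_D$ be the exit time of $X$, let $p_D(t,x,y)$ be the density of the killed process, and let $\delta_D(x):=\dist(x,D^c)$. Set $\Psi_t(x):=\P_x(\tau_D>t)$ on $D$ and $\Psi_t:=0$ off $D$. Define
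\[
U_s(x,y):=s^{-d/\alpha}\Psi_s(x)\Psi_s(y),\qquad k_s(x,y):=U_s(x,y)\1_{\{|x-y|<s^{1/\alpha}\}}.
\]
Let $\Delta_n(t):=\{(s_0,\dots,s_n):s_i>0,\ \sum s_i=t\}$, with the measure $ds:=ds_1\cdots ds_n$. Put $H_0(t,x,y):=k_t(x,y)$ and, for $n\ge1$,
\begin{equation}\label{e:H}
H_n(t,x,y):=\int_{\Delta_n(t)}\!ds\int_{\{|z_i|^\alpha>s_{i-1}\vee s_i,\ 1\le i\le n\}}\!\!\nu^{\otimes n}(d\z)\int_{D^n}\!dw\;
k_{s_0}(x,w_1)\,k_{s_1}(w_1+z_1,w_2)\cdots k_{s_n}(w_n+z_n,y).
\end{equation}
Thus $H_n$ describes $n$ jumps, separated by $n+1$ periods of isotropic local motion. Each period has its own scale $s_i^{1/\alpha}$. This matters because a long jump may be available only from a boundary layer much thinner than $t^{1/\alpha}$.

An open set is Lipschitz, $C^1$ or $C^{1,\eta}$ if near each boundary point it is, in some orthonormal coordinates, the region above the graph of a function of that class.

\begin{thm}\label{T:1}
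Let $D$ be a bounded $C^{1,\eta}$ open set, $\eta\in(0,1]$. There are $t_0>0$ and $N\in\mathbb N$ such that the following hold for $t\in(0,t_0]$ and $x,y\in D$.
\begin{enumerate}
\item[\rm(i)] $\displaystyle p_D(t,x,y)\asymp\sum_{n=0}^N H_n(t,x,y)$.
\item[\rm(ii)] If $a\equiv1$, then $\Psi_t(x)\asymp 1\wedge\big(\delta_D(x)^{\alpha/2}/\sqrt t\,\big)$. In this case {\rm(i)} is explicit in terms of $\delta_D$ and $\mu$.
\end{enumerate}
\end{thm}

For rougher sets we assume that one jump can carry the process well into $D$. Let $\kappa\in(0,1)$ and $F(x,r):=\{z:\kappa r<|z|<r,\ \delta_D(x+z)>\kappa r\}$.

\medskip
\noindent$(\mathbf F_\kappa)$:\quad $\nu(F(x,r))\ge\kappa r^{-\alpha}$ for all $x\in D$ and $r\in(0,\kappa]$.
\medskip

By compactness there is $\eps>0$ with $\mu(\{\theta:\theta\cdot e>\eps\})\ge\eps$ for every unit vector $e$. A bounded $C^1$ set has uniform interior cones of aperture arbitrarily close to that of a half-space. Hence \emph{every bounded $C^1$ open set satisfies $(\mathbf F_\kappa)$ for some $\kappa$, whatever $\mu$ is}. Likewise every bounded Lipschitz open set does when $\supp\mu=S^{d-1}$.

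A bounded Lipschitz open set has finitely many components, at positive distances from one another. Call two components $V,V'$ linked if $V+\supp\nu$ meets $V'$. A \emph{class} is a maximal union of components that are joined by chains of links.

\begin{thm}\label{T:2}
Let $D$ be a bounded Lipschitz open set satisfying $(\mathbf F_\kappa)$. There are $t_0,N,C>0$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For $t\in(0,t_0]$ and $x,y\in D$,
\[
\sum_{n\ge0}C^{-n-1}H_n(t,x,y)\le p_D(t,x,y)\le\sum_{n\le N\log\log(1/t)}C^{n+1}H_n(t,x,y).
\]
In particular, $p_D$ and $\sum_{n\le N\log\log(1/t)}H_n$ agree up to a factor that is a fixed power of $\log(1/t)$.
\item[\rm(ii)] If $x,y$ lie in different classes, then $p_D(t,x,y)=0$. For each class $V$ there is $\lambda_V>0$ such that, for every $T>0$,
\[
p_D(t,x,y)\asymp e^{-\lambda_Vt}\,\Psi_{t_0}(x)\Psi_{t_0}(y),\qquad t\ge T,\ x,y\in V,
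\]
with constants depending on $T$.
\end{enumerate}
\end{thm}

It follows that the Green function $G_D:=\int_0^\infty p_D\,dt$ is comparable to $\int_0^{t_0}p_D\,dt$. So Theorem \ref{T:1} also gives sharp Green function estimates. The next statements do not mention the kernels $H_n$.

\begin{corollary}\label{C:3}
Let $D$ be as in Theorem \ref{T:2}, and let $x,y\in D$.
\begin{enumerate}
\item[\rm(i)] $p_D(t,x,y)\le C\,\Psi_t(x)\Psi_t(y)\,p^\mu(t,y-x)$ for $t\le t_0$.
\item[\rm(ii)] $p_D(2t,x,y)\le(\log(1/t))^C\,p_D(t,x,y)$ for small $t$. If $D$ is $C^{1,\eta}$, then $p_D(2t,x,y)\asymp p_D(t,x,y)$ for $t\le1$.
\item[\rm(iii)] Let $D$ be $C^{1,\eta}$, and consider two symmetric $\alpha$-stable processes with non-degenerate spectral measures $\mu'\le C'\mu$. Then $p'_D(t,x,y)\le Cp_D(t,x,y)$ for $t\le1$, and $G'_D\le CG_D$.
\end{enumerate}
\end{corollary}

Our last theorem shows that the form of these results is forced.

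\begin{thm}\label{T:4}
Let $X$ be the rectilinear $\alpha$-stable process in $\R^3$.
\begin{enumerate}
\item[\rm(i)] There is a bounded smooth open set $D$, consisting of one class, such that
\[
\sup\left\{\frac{p_D(t,x',y)/\Psi_t(x')}{p_D(t,x,y)/\Psi_t(x)}:\ t\le1,\ x,x',y\in D,\ |x-x'|\le t^{1/\alpha}\right\}=\infty .
\]
\item[\rm(ii)] There are a bounded $C^{1,\mathrm{Dini}}$ domain $D$, a constant $c>0$, times $t_n\to0$ and points $x_n,y_n\in D$ such that
\[
p_D(2t_n,x_n,y_n)\ge(\log(1/t_n))^{c}\,p_D(t_n,x_n,y_n).
\]
\end{enumerate}
\end{thm}

By (i), one cannot repair \eqref{e:fact} by replacing $p$ with a function that varies slowly at scale $t^{1/\alpha}$. By (ii), Theorem \ref{T:1} does not extend to $C^{1,\mathrm{Dini}}$ sets. Moreover, any estimate in such sets that does not distinguish $a$ from $2a$ must lose a power of $\log(1/t)$, as Theorem \ref{T:2} does. We do not treat unbounded sets, or Lipschitz sets in which $(\mathbf F_\kappa)$ fails.

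We use Meyer's decomposition \cite{M}, which is a standard tool for heat kernel bounds \cite{BGK}. The comparison of survival probabilities with mean exit times follows the idea of \cite{BGR,CKSV}. Terms with two jumps appear, in a different setting, in the sharp estimates of \cite{CKSV2}. The main difficulty here is to bound the number of jumps that matter. In free space, the elimination step from Carath\'eodory's theorem on convex hulls reduces any chain to $d$ jumps. The shortened chain may leave $D$, but a short chain can be reordered and pushed back inside. A quadratic inequality for $p_D$ then assembles the local estimates.

Section \ref{S:2} collects facts on $\nu$ and on the removal of large jumps. Section \ref{S:3} concerns survival probabilities, and Section \ref{S:4} the geometry of chains. The estimates are proved in Section \ref{S:5}, and Theorem \ref{T:4} in Section \ref{S:6}.

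Constants $c,C$ may change from line to line. Unless stated otherwise they depend only on $d,\alpha,\mu,a_0$ and $D$, and never on the number of jumps. We write $f\asymp g$ if $cg\le f\le Cg$. Kernels on $D\times D$ are extended by zero. The constant $t_0$ is decreased finitely many times.

\section{Heat kernels and large jumps}\label{S:2}

\begin{lemma}\label{L:nu}
{\rm(i)} There is $b_0\in(0,1)$ such that, for all $r>0$,
\[
\big(\nu|_{\{r<|z|<2r\}}\big)^{*2d}(dw)\ge c\,r^{-2d\alpha-d}\,\1_{\{|w|<b_0r\}}\,dw .
\]
{\rm(ii)} Let $g(\rho):=(1+|\rho|)^{-1-\alpha}$, and let $\pi$ be the image of the measure $g(\rho)\,d\rho\,\mu(d\theta)$ on $\R\times S^{d-1}$ under $(\rho,\theta)\mapsto\rho\theta$. Then $\pi^{*(d+1)}\le C\pi^{*d}$.
\end{lemma}

\begin{proof}
(i) By scaling let $r=1$. The linearly independent $d$-tuples of directions have positive $\mu^{\otimes d}$-measure. Hence the $d$-th convolution power dominates $f(w)\,dw$ for some bounded, compactly supported $f\ge0$ with $\int f>0$. By symmetry, the $2d$-th power dominates the convolution of $f$ with $f(-\,\cdot)$. This function is continuous and positive at $0$.

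(ii) Fix $\theta_0,\dots,\theta_d$ and a non-trivial relation $\sum b_i\theta_i=0$. Split $\R^{d+1}$ according to the index $j$, with $b_j\ne0$, that minimizes $|\rho_j/b_j|$. On the $j$-th part put $\rho_i':=\rho_i-b_i\rho_j/b_j$ for $i\ne j$. Then $\sum_i\rho_i\theta_i=\sum_{i\ne j}\rho_i'\theta_i$. Also $|\rho_i'|\le2|\rho_i|$, so $g(\rho_i)\le2^{1+\alpha}g(\rho_i')$. The substitution has Jacobian one. Thus, for Borel $f\ge0$,
\[
\int f\Big(\sum_i\rho_i\theta_i\Big)\prod_ig(\rho_i)\,d\rho_i\le2^{d(1+\alpha)}\|g\|_{L^1}\sum_{j=0}^d\int f\Big(\sum_{i\ne j}\rho_i'\theta_i\Big)\prod_{i\ne j}g(\rho_i')\,d\rho_i' .
\]
Now integrate in $\theta_0,\dots,\theta_d$.
\end{proof}

We need the following known result. Suppose that a regular symmetric pure jump Dirichlet form on $L^2(\R^d)$, with jump kernel $J(x,dy)$, satisfies
\begin{gather*}
\sup_x\int\Big(1\wedge\frac{|x-y|^2}{r^2}\Big)J(x,dy)\le Cr^{-\alpha},\\
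\iint_{B(x_0,r)^2}(f(x)-f(y))^2\,dx\,dy\le Cr^{d+\alpha}\iint_{B(x_0,Cr)^2}(f(x)-f(y))^2J(x,dy)\,dx
\end{gather*}
for all $r>0$ and $x_0$. The first bound gives the tail condition of \cite{GHH} and, through Lipschitz cutoff functions, its capacity condition. The second is the Poincar\'e inequality. By \cite{GH,GHH} (see also \cite{KS,Liu}), the form is then conservative, and each open set $O$ has a symmetric heat kernel $p_O$ that is locally H\"older continuous on $O\times O$. Moreover,
\begin{equation}\label{e:due}
p_O(t,x,y)\le Ct^{-d/\alpha},
\end{equation}
and there is $\eps_0>0$ such that $p_{B(x,r)}(t,u,v)\ge ct^{-d/\alpha}$ whenever $t^{1/\alpha}\le\eps_0r$ and $u,v\in B(x,\eps_0t^{1/\alpha})$.

For $\mathcal E$ the first hypothesis is clear. For the second, apply Lemma \ref{L:nu}(i) with radius $2r/b_0$, write $f(y)-f(x)$ as a sum of $2d$ increments, and use the Cauchy--Schwarz inequality. As usual, $X$ can therefore be started at every point, and its L\'evy system is $a(x,x+z)\nu(dz)\,dt$; compare \cite{CK}. Iterating the lower bound, we find for each $L\ge1$ constants $\eps,c>0$ with
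\begin{equation}\label{e:lle}
p_{B(x,r)}(t,u,v)\ge cr^{-d}\qquad\text{for } L^{-1}r^\alpha\le t\le Lr^\alpha,\quad u,v\in B(x,\eps r).
\end{equation}
In particular,
\begin{equation}\label{e:stay}
\P_x(\tau_{B(x,r)}>Lr^\alpha)\ge c(L)>0 .
\end{equation}

Let $T_s$ be the time of the first jump of size greater than $s^{1/\alpha}$. Such jumps occur at rate at most $C/s$. For kernels $f,g$ on $D\times D$ write
\[
(fJ_sg)(x,y):=\int_D\int_{|z|^\alpha>s}f(x,w)\,a(w,w+z)\,g(w+z,y)\,\nu(dz)\,dw .
\]
Let $q_s(t)=q_s(t,x,y)$ be the density of $X$ killed at $\tau_D\wedge T_s$, and put $q_\infty:=p_D$, $J_\infty:=0$. The L\'evy system and the strong Markov property give
\begin{align}
p_D(t)&=q_s(t)+\int_0^tq_s(\sigma)J_s\,p_D(t-\sigma)\,d\sigma,\label{e:duh}\\
q_{s'}(t)&=\sum_{n\ge0}\int_{\Delta_n(t)}q_s(\sigma_0)(J_s-J_{s'})q_s(\sigma_1)\cdots(J_s-J_{s'})q_s(\sigma_n)\,d\sigma,\qquad s<s'\le\infty.\label{e:meyer}
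\end{align}
These identities hold pointwise. Indeed, solving the operator form of \eqref{e:duh} gives
\[
q_s(t)=\sum_{n\ge0}(-1)^n\int_{\Delta_n(t)}p_D(\sigma_0)J_s\cdots J_sp_D(\sigma_n)\,d\sigma .
\]
Applying \eqref{e:due} to the longest time bounds the $n$-th term by $C(t/(n+1))^{-d/\alpha}(Ct/s)^n/n!$. So $q_s(t)$ is symmetric and continuous on $D\times D$. The same bound shows that the right sides of \eqref{e:duh} and \eqref{e:meyer} are continuous.

\begin{lemma}\label{L:exit}
There is $\gamma>0$ such that for all $x\in\R^d$, $s,t,\rho>0$ and $\vartheta\in(0,1)$,
\begin{gather}
\P_x\big(\tau_{B(x,\rho)}\le s,\ \tau_{B(x,\rho)}<T_s\big)\le Ce^{-4\gamma\rho/s^{1/\alpha}},\label{e:exp}\\
\P_x\big(\tau_{B(x,\rho)}\le t\big)\le C(\vartheta)\,(t/\rho^\alpha)^\vartheta.\label{e:exit}
\end{gather}
\end{lemma}

\begin{proof}
Let $r:=s^{1/\alpha}$. By \eqref{e:stay}, $\E_ye^{-\tau_{B(y,r)}/s}\le1-c$ for all $y$. Consider the successive exits from balls of radius $r$ centered at the current position. Before $T_s$, each exit moves the process by at most $2r$. So the event in \eqref{e:exp} requires $j:=\lfloor\rho/(2r)\rfloor$ exits by time $s$, which has probability at most $e(1-c)^j$. For \eqref{e:exit} we may assume $t\le\rho^\alpha$. Use \eqref{e:exp} and $\P_x(T_s\le t)\le Ct/s$ with $s:=t^{1-\vartheta}\rho^{\alpha\vartheta}\ge t$.
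\end{proof}

\section{Survival probabilities}\label{S:3}

In Sections \ref{S:3}--\ref{S:5}, $D$ is a bounded Lipschitz open set satisfying $(\mathbf F_\kappa)$.

\begin{lemma}\label{L:surv}
There is $\chi\in(0,1)$ such that for $0<s\le t\le t_0$ and $x\in D$,
\begin{gather}
\Psi_t(x)\le\frac1t\int_0^t\Psi_\sigma(x)\,d\sigma\le C\,\P_x\big(t<\tau_D,\ \delta_D(X_t)>\kappa t^{1/\alpha}/2\big)\le C\Psi_t(x),\label{e:int}\\
\Psi_s(x)\le C(t/s)^\chi\,\Psi_t(x).\label{e:scal}
\end{gather}
\end{lemma}

\begin{proof}
Let $r:=t^{1/\alpha}$. Let $Z$ count the times $\sigma\le t\wedge\tau_D$ such that $X_{\sigma-}\in D$, the jump at $\sigma$ belongs to $F(X_{\sigma-},r)$, and $X$ stays in $B(X_\sigma,\kappa r/2)$ during $[\sigma,\sigma+t]$. No jump larger than $\kappa r$ occurs in $(\sigma,\sigma+t]$, so $Z\le1$. If $Z=1$, then $t<\tau_D$ and $\delta_D(X_t)>\kappa r/2$. By the L\'evy system, $(\mathbf F_\kappa)$ and \eqref{e:stay}, we have $\E_xZ\ge ct^{-1}\int_0^t\Psi_\sigma(x)\,d\sigma$. This proves \eqref{e:int}.

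Hence $I(t):=\int_0^t\Psi_\sigma(x)\,d\sigma$ satisfies $I\le C_1tI'$ a.e., with some $C_1>1$. Therefore
\[
s\Psi_s(x)\le I(s)\le(s/t)^{1/C_1}I(t)\le C_1(s/t)^{1/C_1}\,t\,\Psi_t(x).\qedhere
\]
\end{proof}

Fix $\vartheta$ with $\chi\vee\frac12<\vartheta<1$.

\begin{lemma}\label{L:tight}
For $t\le t_0$, $\rho>0$ and $x\in D$,
\[
\P_x\big(\tau_{B(x,\rho)}\le t,\ \tau_{B(x,\rho)}<\tau_D\big)\le C(t/\rho^\alpha)^\vartheta\,\Psi_t(x).
\]
\end{lemma}

\begin{proof}
For $j\ge1$ put $\sigma_j:=2^{-j}t$ and $\rho_j:=\rho/(2j^2)$, so that $\sum\rho_j<\rho$. On the event in question there is $j$ such that $\sigma_j<\tau_D$ and $X$ leaves $B(X_{\sigma_j},\rho_j)$ during $[\sigma_j,2\sigma_j]$. By the Markov property, \eqref{e:exit} and \eqref{e:scal}, the probability is at most
\[
C\sum_j\Psi_{\sigma_j}(x)\,(\sigma_j/\rho_j^\alpha)^\vartheta\le C\Psi_t(x)\,(t/\rho^\alpha)^\vartheta\sum_j2^{j(\chi-\vartheta)}j^{2\alpha}.\qedhere
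\]
\end{proof}

\begin{lemma}\label{L:q}
Let $t\le s\le t_0$, $r:=s^{1/\alpha}$ and $x,y\in D$. Then $p_D(t,x,y)\le CU_t(x,y)$, and
\begin{gather}
\int_Dq_s(t,x,w)\,e^{2\gamma|x-w|/r}\,dw\le C\Psi_t(x),\label{e:q1}\\
q_s(t,x,y)\le CU_t(x,y)\,e^{-\gamma|x-y|/r}.\label{e:q2}
\end{gather}
\end{lemma}

\begin{proof}
For the first bound, write $p_D(t)$ as a product of three kernels at time $t/3$. Apply \eqref{e:due} to the middle one and use \eqref{e:scal}.

Let $\rho\ge3r$. If $X$ leaves $B(x,r)$ before $T_s$, it lands within distance $2r$ of $x$. The strong Markov property at that time, Lemma \ref{L:tight} and \eqref{e:exp} give
\[
\P_x\big(|X_t-x|>\rho,\ t<\tau_D\wedge T_s\big)\le C\Psi_t(x)\,e^{-4\gamma\rho/r}.
\]
This implies \eqref{e:q1}. Finally, write $q_s(t,x,y)=\int q_s(t/2,x,w)\,q_s(t/2,w,y)\,dw$. Where $|w-x|\ge|x-y|/2$, use \eqref{e:q1} for the first factor and $q_s(t/2,w,y)\le Ct^{-d/\alpha}\Psi_t(y)$ for the second. Elsewhere exchange $x$ and $y$. Together with \eqref{e:scal}, this gives \eqref{e:q2}.
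\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}(ii)]
Let $V$ be a component of $D$. The function $x\mapsto\E_x\tau_V$ is the weak solution of the Dirichlet problem in $V$ with right-hand side $1$. For every non-degenerate symmetric stable operator and every bounded $C^{1,\eta}$ domain, this solution is comparable to $\delta_V^{\alpha/2}$. This is the boundary estimate together with the Hopf lemma of \cite[Section 2.6]{FR}; see also \cite{Gr}.

The function $u(x):=\E_x\tau_D$ is bounded, by \eqref{e:due} and the Markov property. Since $\dist(V,D\setminus V)>0$, the L\'evy system gives $\P_x(X_{\tau_V}\in D)\le C\E_x\tau_V$ for $x\in V$. Hence $u\asymp\delta_D^{\alpha/2}$ on $D$.

If $\delta_D(x)>t^{1/\alpha}$, then $\Psi_t(x)\asymp1$ by \eqref{e:stay}. Otherwise we use
\[
u(x)=\int_0^t\Psi_\sigma(x)\,d\sigma+\E_x[u(X_t);\,t<\tau_D].
\]
By \eqref{e:int}, the right side is at least $c\sqrt t\,\Psi_t(x)$. On the other hand $u(X_t)\le C(t^{1/\alpha}+|X_t-x|)^{\alpha/2}$. Since $\vartheta>1/2$, Lemma \ref{L:tight} and \eqref{e:int} bound the right side by $C\sqrt t\,\Psi_t(x)$.
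\end{proof}

\section{Chains of jumps}\label{S:4}

A \emph{chain} from $x$ is a sequence $\z=(z_1,\dots,z_n)$, $n\ge0$. Its \emph{vertices} are $x_0:=x$ and $x_i:=x+z_1+\dots+z_i$.

Since $D$ is Lipschitz, there are $R_0,c_1\in(0,1)$ such that each $x\in D$ admits a unit vector $e$ with
\begin{equation}\label{e:cone}
\delta_D(w+he)\ge c_1(\delta_D(w)+h)\qquad\text{for }w\in D\cap B(x,R_0),\ 0\le h\le R_0 .
\end{equation}
If $\delta_D(x)<3R_0$, take the vertical direction of a boundary chart. Otherwise any $e$ will do.

\begin{lemma}\label{L:route}
There are an integer $m\ge2$ and $c_0\in(0,1)$ with the following property. Let $x,y\in D$, $|x-y|\le R\le c_0$ and $0<\rho\le c_0R$. Then the chains of $m$ jumps from $x$ that satisfy
\[
c_0R<|z_i|<R\ \ (1\le i\le m),\qquad\delta_D(x_i)>c_0R\ \ (0<i<m),\qquad|x_m-y|<\rho
\]
form a set of $\nu^{\otimes m}$-measure at least $cR^{-m\alpha}(\rho/R)^d$.
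\end{lemma}

\begin{proof}
Choose $z\in F(x,R)$ and $z'\in F(y,R)$. The first jump will be $z$ and the last one $-z'$. By $(\mathbf F_\kappa)$, these choices have measure at least $\kappa^2R^{-2\alpha}$.

Let $h:=4R/c_1$, and consider the polygon through $x+z$, $x+z+he$, $y+z'+he$ and $y+z'$. Its length is at most $CR$. By \eqref{e:cone}, $\delta_D\ge c_1\kappa R$ on it, provided $c_0$ is small. Put $R':=c_1\kappa R/(10d)$. Choose points $y_0=x+z,\ y_1,\dots,y_j=y+z'$ on the polygon, with consecutive distances less than $b_0R'/3$ and with $j$ a fixed constant.

Let $\rho'\le b_0R'/3$. By Lemma \ref{L:nu}(i), from any point of $B(y_{i-1},b_0R'/3)$ one reaches $B(y_i,\rho')$ by $2d$ jumps with sizes in $(R',2R')$, on a set of measure at least $cR^{-2d\alpha}(\rho'/R)^d$. All vertices on the way are within $5dR'=c_1\kappa R/2$ of the polygon. Take $\rho'=b_0R'/3$ for $i<j$ and $\rho'=\rho$ for $i=j$. This proves the lemma with $m=2dj+2$ and $c_0$ small.
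\end{proof}

The next lemma turns a family of chains into a lower bound for a product of kernels.

\begin{lemma}\label{L:transfer}
Let $n\ge2$, and let $\mathcal Z$ be a Borel set of chains of $n$ jumps from $x$ with $|x_n-y|<\rho$. Let $f_0,\dots,f_n$ be non-negative kernels. Suppose that $f_i(w,w')\ge\phi/|B(0,\rho)|$ whenever $\z\in\mathcal Z$, $0<i<n$ and $w,w'\in B(x_i,2\rho)$. Then
\begin{multline*}
\int_{\mathcal Z}\int f_0(x,w_1)f_1(w_1+z_1,w_2)\cdots f_n(w_n+z_n,y)\,dw\,\nu^{\otimes n}(d\z)\\
\ge\frac{\phi^{n-1}\,\nu^{\otimes n}(\mathcal Z)}{|B(0,\rho)|}\int_{B(x,\rho)}f_0(x,w)\,dw\int_{B(y,\rho)}f_n(w,y)\,dw .
\end{multline*}
\end{lemma}

\begin{proof}
Restrict the integral to $w_i\in B(x_{i-1},\rho)$ for $i<n$ and to $w_n\in B(y-z_n,\rho)\subset B(x_{n-1},2\rho)$. For $0<i<n$, both arguments of $f_i$ then lie in $B(x_i,2\rho)$.
\end{proof}

\begin{lemma}\label{L:Hlow}
Let $s\le t_0$, $r:=s^{1/\alpha}$, $n\ge2$ and $\rho_n:=\frac14(s/(4n))^{1/\alpha}$. Let $x,y\in D$, and let $\mathcal Z$ be a Borel set of chains of $n$ jumps from $x$ such that all $|z_i|>r$, $\delta_D(x_i)>2r$ for $0<i<n$, and $|x_n-y|<\rho_n$. Then
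\[
H_n(s,x,y)\ge c^n(s/n)^n\,U_s(x,y)\,\nu^{\otimes n}(\mathcal Z).
\]
\end{lemma}

\begin{proof}
In \eqref{e:H} restrict $s_1,\dots,s_n$ to $(s/(4n),s/(2n))$, so that $s/2<s_0<s$. Apply Lemma \ref{L:transfer} with $f_i=k_{s_i}$ and $\rho=\rho_n$. On $B(x_i,2\rho)$ we have $\delta_D>r$, and hence $\Psi_{s_i}\ge c$ by \eqref{e:stay}. So $\phi$ can be taken to be a constant.

By $(\mathbf F_\kappa)$, $B(x,\rho)$ contains a ball of radius $\kappa\rho/4$ on which $\delta_D\ge\kappa\rho/4$. On this ball $\Psi_{s/n}\ge c$, and so $\Psi_s\ge c/n$ by \eqref{e:scal}. Therefore
\[
\int_{B(x,\rho)}k_{s_0}(x,w)\,dw\ge c\,n^{-1-d/\alpha}\,\Psi_s(x).
\]
The same holds at $y$. Powers of $n$ are absorbed in $c^n$.
\end{proof}

\begin{lemma}\label{L:poly}
There is $N_1$ such that, if $x,y$ lie in the same class and $t\le t_0$, then
\[
\sum_{n\le N_1}H_n(t,x,y)\ge c\,t^{N_1}\,\Psi_t(x)\Psi_t(y).
\]
\end{lemma}

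\begin{proof}
There are finitely many components, and each is a bounded Lipschitz domain. Hence we can find $l\in\mathbb N$, $R'>0$ and a finite set $Z_0\subset\supp\nu\setminus\{0\}$ with the following property. Any $x,y$ in one class are joined by points $x=y_0,\dots,y_j=y$, with $1\le j\le l$ and $\delta_D(y_i)>R'$ for $0<i<j$. Each step $y_i-y_{i-1}$ either has length at most $c_0/2$ or belongs to $Z_0$, and the last step is of the first kind.

Let $\eps:=\min\{R',c_0^2,\min_{z\in Z_0}|z|\}/(4l)$. Follow each step of the first kind by Lemma \ref{L:route} with $R=c_0$ and $\rho=\eps$. Follow each step of the second kind by one jump within $\eps$ of the prescribed vector. In the last step use $\rho=\rho_n$ instead, where $n\le ml$ is the total number of jumps. The deviation from the points $y_i$ never exceeds $l\eps$. We obtain a set of chains of measure at least $ct^{d/\alpha}$, in which the jump sizes and the values $\delta_D(x_i)$, $0<i<n$, are bounded below by a constant. For small $t_0$, Lemma \ref{L:Hlow} applies.
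\end{proof}

We now allow chains to leave $D$. Given $x,y\in D$ and $s=r^\alpha$, define the \emph{defect} of a chain from $x$ by
\[
\omega(\z):=r^{-1}\max\big\{|x_n-y|,\ \dist(x_1,D),\dots,\dist(x_n,D)\big\}.
\]
Put $\bar\nu:=s\,\nu|_{\{|z|>r\}}$. Its total mass does not depend on $s$. Let $\beta:=2m\alpha+2d+2$.

\begin{lemma}\label{L:lift}
There is $R_1>0$ such that, for $s\le t_0$, $x,y\in D$ and $n\ge0$, the quantity
\[
\Theta_n:=\int_{\{|x-y|+\sum|z_i|\le R_1\}}(1+\omega(\z))^{-\beta}\,\bar\nu^{\otimes n}(d\z)
\]
satisfies $U_s(x,y)\,\Theta_n\le C^{n+1}\,n!\,H_{n+2m}(s,x,y)$.
\end{lemma}

\begin{proof}
On the domain of integration $r\omega\le R_1$. For an integer $h$ with $1\le h\le R_1/r+1$, let $\mathcal Z_h$ be the part of this domain where $\omega<h$. With $e$ from \eqref{e:cone}, put
\[
v:=\frac{5hr}{c_1}\,e,\qquad R:=\Big(\frac5{c_1}+\frac3{c_0}\Big)hr .
\]
If $R_1$ and $t_0$ are small, then $R\le c_0$ and $R_1+R<R_0$.

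We build chains of $n':=n+2m$ jumps. First go from $x$ to $B(x+v,r)$ by Lemma \ref{L:route}. Next perform the jumps of some $\z\in\mathcal Z_h$. This visits points within $r$ of $x_i+v$, $0\le i\le n$. By \eqref{e:cone}, their distance to $D^c$ exceeds $5hr-hr-r>2r$. The last of these points is within $R$ of $y$. From there go to $B(y,\rho_{n'})$ by Lemma \ref{L:route} again.

Since $c_0R\ge3r$, the resulting chains satisfy the hypotheses of Lemma \ref{L:Hlow}. Their measure is at least
\[
c\,s^{-n'}h^{-2m\alpha-2d}\,(\rho_{n'}/r)^d\,\bar\nu^{\otimes n}(\mathcal Z_h).
\]
As $(n')^{n'}\le C^{n+1}n!$, we obtain
\[
U_s(x,y)\,\bar\nu^{\otimes n}(\mathcal Z_h)\le C^{n+1}n!\,h^{\beta-2}H_{n'}(s,x,y).
\]
Finally, $\Theta_n\le\sum_hh^{-\beta}\,\bar\nu^{\otimes n}(\mathcal Z_h)$.
\end{proof}

\section{Dirichlet heat kernel estimates}\label{S:5}

\subsection{Upper bound estimates}
We keep the notation $r=s^{1/\alpha}$, $\omega$, $\bar\nu$ and $\Theta_n$.

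\begin{lemma}\label{L:meyer}
For $s\le t_0$, $1<M\le\infty$ and $x,y\in D$,
\begin{align}
q_{M^\alpha s}(s,x,y)&\le U_s(x,y)\sum_{n\ge0}\frac{C^{n+1}}{n!}\int_{\{\max|z_i|\le Mr\}}e^{-\gamma\omega(\z)}\,\bar\nu^{\otimes n}(d\z),\label{e:M1}\\
p_D(s,x,y)&\le CU_s(x,y)\sum_{n=0}^d\int e^{-\gamma|x_n-y|/r}\,\bar\nu^{\otimes n}(d\z).\label{e:M2}
\end{align}
\end{lemma}

\begin{proof}
Use \eqref{e:meyer} with $s'=M^\alpha s$. The term $n=0$ is covered by \eqref{e:q2}. For $n\ge1$, fix the times and the jumps, and consider
\[
\int_{D^n}q_s(\sigma_0,x,w_1)\,q_s(\sigma_1,w_1+z_1,w_2)\cdots q_s(\sigma_n,w_n+z_n,y)\,dw .
\]
Let $\xi_i$ be the second space argument of the $i$-th factor minus the first. Where the integrand is non-zero, $x_i+\xi_0+\dots+\xi_{i-1}=w_i+z_i\in D$. Also $y=x_n+\sum_i\xi_i$. Hence $r\omega(\z)\le\sum|\xi_i|$, and we may insert the factor $e^{-\gamma\omega(\z)}\prod_ie^{\gamma|\xi_i|/r}\ge1$.

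Apply \eqref{e:q2} to the factor with the longest time, which is at least $s/(n+1)$. Integrate the others by \eqref{e:q1} and symmetry, working outwards from that factor. The integral is at most
\[
C^{n+1}r^{-d}\,\Psi_{\sigma_0}(x)\Psi_{\sigma_n}(y)\,e^{-\gamma\omega(\z)}\le C^{n+1}U_s(x,y)\,(s/\sigma_0)^\chi(s/\sigma_n)^\chi\,e^{-\gamma\omega(\z)} .
\]
The integral of $(s/\sigma_0)^\chi(s/\sigma_n)^\chi$ over $\Delta_n(s)$ equals $s^n\Gamma(1-\chi)^2/\Gamma(n+1-2\chi)$, which is at most $C^ns^n/n!$. This proves \eqref{e:M1}.

For \eqref{e:M2}, take $M=\infty$ and use $r\omega\ge|x_n-y|$. Rescale so that $r=1$, and let $\psi:=e^{-\gamma|\cdot|}$. We have $\bar\nu\le C\pi$ and $\pi\le2\bar\nu+\pi|_{\{|z|\le1\}}$. Also $\pi|_{\{|z|\le1\}}*\psi\le C\psi$. By Lemma \ref{L:nu}(ii),
\[
\bar\nu^{*n}*\psi\le C^n\,\pi^{*(n\wedge d)}*\psi\le C^{n+1}\sum_{j\le d}\bar\nu^{*j}*\psi .
\]
Summing over $n$ gives \eqref{e:M2}.
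\end{proof}

For the rest of this subsection fix $t\le t_0$, and put
\[
b:=2\beta/\alpha>2,\qquad M:=t^{-\eta/(2b\alpha)},
\]
where we take $\eta=1$ if $D$ is only Lipschitz. For $s\le t$ we then have
\begin{equation}\label{e:flat}
M^br\le t^{1/(2\alpha)},\qquad(M^br)^{1+\eta}\le r .
\end{equation}

\begin{prop}\label{P:local}
If $s\le t$, $x,y\in D$ and $|x-y|\le M^2r$, then
\[
q_{M^\alpha s}(s,x,y)\le\sum_{n\le n_0}C^{n+1}H_n(s,x,y).
\]
Here $n_0=d+2m$ if $D$ is $C^{1,\eta}$, and $n_0\le C\log\log(1/t)$ in general.
\end{prop}

\begin{proof}
\textbf{Case 1: $D$ is $C^{1,\eta}$.} We estimate the right side of \eqref{e:M2}. The empty chain has defect at most $M^2$, so Lemma \ref{L:lift} gives $M^{-2\beta}U_s(x,y)\le CH_{2m}(s,x,y)$. Since $\bar\nu(|z|>M^br)=CM^{-2\beta}$, the chains with a jump larger than $M^br$ contribute at most $CH_{2m}(s,x,y)$.

Consider the remaining chains, with $n\le d$. If $\delta_D(x)>dM^br$, all their vertices lie in $D$, and $\omega=|x_n-y|/r$. Otherwise let $x^*\in\partial D$ be nearest to $x$, let $e$ be the inner normal at $x^*$, and put $\ell(w):=(w-x^*)\cdot e$. The ball $B:=B(x^*,3dM^br)$ contains $y$ and all vertices. By \eqref{e:flat},
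\[
\ell\ge-Cr\ \text{ on }D\cap B,\qquad\dist(w,D)\le\ell(w)^-+Cr\ \text{ for }w\in B .
\]
The endpoint $x_n$ and the measure $\bar\nu^{\otimes n}$ are invariant under permutations of the jumps. At the cost of a factor $d!$, we may thus assume $z_1\cdot e\ge\dots\ge z_n\cdot e$. Then $i\mapsto\ell(x_i)$ is concave, so
\[
\ell(x_i)\ge\ell(x)\wedge\ell(x_n)\ge-Cr-|x_n-y| .
\]
Hence $\omega\le C+|x_n-y|/r$ in both situations. The remaining chains therefore contribute at most $CU_s(x,y)\sum_{n\le d}\Theta_n$, and Lemma \ref{L:lift} finishes this case.

\smallskip
\textbf{Case 2: $D$ is Lipschitz.} Let $\z$ be a chain occurring in \eqref{e:M1}. List the numbers $|z_i|/r$ as $M\ge\zeta_1\ge\dots\ge\zeta_n>1$, and put $\Pi_j:=\prod_{i>j}\zeta_i$. Let $l$ be the least $j\ge0$ such that $j=n$ or $\zeta_{j+1}\le2\Pi_j^{1/b}$.

For $j<l$ we have $\Pi_j\ge\zeta_{j+1}>2\Pi_j^{1/b}$. Thus $\Pi_j>2$ and $\Pi_{j+1}<\Pi_j^{1-1/b}$. If $l\ge1$, then also $\Pi_0<M^b$, and consequently $2<M^{b(1-1/b)^{l-1}}$. So $l\le n_1$ for some $n_1\le C\log\log(1/t)$.

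Let $\z'$ be obtained from $\z$ by deleting the $n-l$ smallest jumps. Their total length is at most $2n\Pi_l^{1/b}r$. Hence $1+\omega(\z')\le(1+2n)\,\Pi_l^{1/b}\,(1+\omega(\z))$. Since $\beta/b=\alpha/2$,
\[
e^{-\gamma\omega(\z)}\le C^{n+1}\,\Pi_l^{\alpha/2}\,(1+\omega(\z'))^{-\beta}.
\]
We can now integrate out the deleted jumps, because $\int(|z|/r)^{\alpha/2}\,\bar\nu(dz)$ is a finite constant. There are $\binom nl$ choices for their positions. The kept jumps satisfy $|x-y|+\sum|z_i'|\le2M^2r\le R_1$. So \eqref{e:M1} yields
\[
q_{M^\alpha s}(s,x,y)\le U_s(x,y)\sum_{l\le n_1}\Theta_l\sum_{n\ge l}\frac{C^{n+1}}{n!}\binom nl\le U_s(x,y)\sum_{l\le n_1}\frac{C^{l+1}}{l!}\,\Theta_l .
\]
Apply Lemma \ref{L:lift}.
\end{proof}

\begin{prop}\label{P:upper}
For every $K>0$ there is $C=C(K)$ such that, for $t\le t_0$ and $x,y\in D$,
\[
p_D(t,x,y)\le\sum_{n\le C(n_0+1)}C^{n+1}H_n(t,x,y)+Ct^K\,\Psi_t(x)\Psi_t(y).
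\]
\end{prop}

\begin{proof}
For $f\ge0$ on $(0,t]\times D\times D$, let $\|f\|$ be the least constant $A$ such that, for all $s,x,y$,
\[
f(s,x,y)\le AU_s(x,y),\qquad\int_Df(s,x,w)\,dw\le A\Psi_s(x),\qquad\int_Df(s,w,y)\,dw\le A\Psi_s(y).
\]
By Lemma \ref{L:q}, $\|p_D\|\le C$. Define
\[
(f\star g)(s):=\int_0^sf(\sigma)\,J_{M^\alpha s}\,g(s-\sigma)\,d\sigma .
\]

\textbf{Step 1.} We claim that
\begin{equation}\label{e:star}
\|f\star g\|\le CM^{-\alpha}\|f\|\,\|g\|,\qquad H_n\star H_l\le a_0H_{n+l+1}.
\end{equation}
The second inequality is immediate from \eqref{e:H}, because the connecting jump is larger than $s^{1/\alpha}$.

For the first, note that the jumps in $J_{M^\alpha s}$ have total rate at most $CM^{-\alpha}/s$. For $\sigma\le s/2$, use the integral bound for $f$ and the pointwise bound for $g$. This part of $(f\star g)(s,x,y)$ is at most
\[
CM^{-\alpha}\|f\|\,\|g\|\,s^{-d/\alpha}\,\Psi_{s/2}(y)\,\frac1s\int_0^s\Psi_\sigma(x)\,d\sigma\le CM^{-\alpha}\|f\|\,\|g\|\,U_s(x,y),
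\]
by Lemma \ref{L:surv}. The range $\sigma>s/2$ is symmetric. Likewise, the integral of $f\star g$ in $y$ is at most $CM^{-\alpha}\|f\|\|g\|\,s^{-1}\int_0^s\Psi_\sigma(x)\,d\sigma$, and similarly for the integral in $x$. This proves \eqref{e:star}.

\smallskip
\textbf{Step 2.} In \eqref{e:M1} we have $\omega\ge|x-y|/r-nM$. Therefore $e^{-\gamma\omega}\le e^{-\gamma\omega/M}\le e^{\gamma n}e^{-\gamma|x-y|/(Mr)}$. Combining this with Proposition \ref{P:local}, we get $q_{M^\alpha s}(s)\le G_0(s)+E(s)$ for $s\le t$, where
\[
G_0:=\sum_{n\le n_0}C^{n+1}H_n,\qquad E(s,x,y):=CU_s(x,y)\,e^{-\gamma|x-y|/(Mr)}\,\1_{\{|x-y|>M^2r\}} .
\]
Note that $\|E\|\le CM^de^{-\gamma M/2}$. By \eqref{e:duh} and $q_{M^\alpha s}\le p_D$,
\begin{equation}\label{e:quad}
p_D\le G_0+E+p_D\star p_D .
\end{equation}

\smallskip
\textbf{Step 3.} Put $G_{j+1}:=G_0+G_j\star G_j$ and $E_j:=(p_D-G_j)^+$. Since $p_D=(p_D\wedge G_j)+E_j$, inequality \eqref{e:quad} gives
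\[
E_{j+1}\le E+E_j\star p_D+p_D\star E_j .
\]
We have $\|E_0\|\le\|p_D\|\le C$. By \eqref{e:star} and induction,
\[
\|E_j\|\le C(j)M^{-j\alpha},\qquad G_j\le\sum_{n<2^j(n_0+1)}C(j)^{n+1}H_n .
\]
Finally $p_D(t)\le G_j(t)+\|E_j\|U_t$. As $M$ is a fixed negative power of $t$, we can choose $j$, independently of $t$, so that $M^{-j\alpha}t^{-d/\alpha}\le t^K$.
\end{proof}

\subsection{Lower bound estimates}

\begin{lemma}\label{L:k}
For $s\le t_0$ and $x,y\in D$, $\ k_s(x,y)\le Cq_s(s,x,y)$.
\end{lemma}

\begin{proof}
Let $R:=s^{1/\alpha}$, $|x-y|<R$ and $s_*:=c_0^\alpha s$. Expand $q_s(s)$ in terms of $q_{s_*}$ by \eqref{e:meyer}, and keep only the term $n=m$. Restrict the times to $\sigma_0,\sigma_m<\eps's$ and $\sigma_i>s/(2m)$ for $0<i<m$. For a small constant $\eps'$, chosen below, this set has measure at least $cs^m$.

We apply Lemma \ref{L:transfer} with $f_i=q_{s_*}(\sigma_i)$ to the chains of Lemma \ref{L:route}. For $0<i<m$ we have $q_{s_*}\ge p_{B(x_i,c_0R/2)}$, since a path in this ball has no jump larger than $c_0R$. By \eqref{e:lle}, there is a constant $\eps\le c_0/2$ such that, with $\rho:=\eps R$, we have $f_i\ge cR^{-d}$ on $B(x_i,2\rho)^2$. By Lemma \ref{L:tight}, if $\eps'$ is small enough,
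\[
\int_{B(x,\rho)}q_{s_*}(\sigma_0,x,w)\,dw\ge\P_x\big(\sigma_0<\tau_{D\cap B(x,\rho)}\big)\ge\tfrac12\Psi_{\sigma_0}(x)\ge\tfrac12\Psi_s(x).
\]
The same holds at $y$. Hence $q_s(s,x,y)\ge c\,s^mR^{-m\alpha-d}\,\Psi_s(x)\Psi_s(y)=c\,U_s(x,y)$.
\end{proof}

\begin{prop}\label{P:lower}
For $t\le t_0$, $n\ge0$ and $x,y\in D$, $\ H_n(t,x,y)\le C^{n+1}p_D(t,x,y)$.
\end{prop}

\begin{proof}
By Lemma \ref{L:k},
\[
H_n(t)\le C^{n+1}\int_{\Delta_n(t)}q_{s_0}(s_0)\,J_{s_0\vee s_1}\,q_{s_1}(s_1)\cdots J_{s_{n-1}\vee s_n}\,q_{s_n}(s_n)\,ds .
\]
Integrate the last integral against $f(y)\,dy$, with $f\ge0$. Applying the L\'evy system formula $n$ times, we obtain $\E_x[Z_nf(X_t);\,t<\tau_D]$. Here $Z_n$ counts the tuples $0=\sigma_0<\sigma_1<\dots<\sigma_n<\sigma_{n+1}=t$ with the following property, where $s_i:=\sigma_{i+1}-\sigma_i$. For $1\le i\le n$ the jump at $\sigma_i$ is larger than $(s_{i-1}\vee s_i)^{1/\alpha}$, and for $0\le i\le n$ no jump in $(\sigma_i,\sigma_{i+1})$ is larger than $s_i^{1/\alpha}$.

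In such a tuple, each selected jump is strictly larger than all jumps in the two adjacent open intervals. Let $A_n$ be the supremum, over all c\`adl\`ag paths and all bounded open time intervals, of the number of $n$-tuples with this weaker property. For $n\ge1$, the earliest of the largest jumps in the interval must be selected. If it is the $j$-th selected jump, the others form tuples of the same kind on its two sides. So $A_0=1$ and $A_n\le\sum_{j=1}^nA_{j-1}A_{n-j}$. Thus $A_n$ is at most the $n$-th Catalan number, and $Z_n\le4^n$.

This proves the claim for a.e.\ $y$. It extends to all $y\in D$, because $p_D(t,x,\cdot)$ is continuous and $H_n(t,x,\cdot)$ is lower semicontinuous by Fatou's lemma.
\end{proof}

\subsection{Proofs of Theorems \ref{T:1} and \ref{T:2} and of Corollary \ref{C:3}}

\begin{proof}[Proof of Theorems \ref{T:1}(i) and \ref{T:2}]
The lower bounds follow from Proposition \ref{P:lower}, after doubling $C$ in order to sum the series.

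The killed process can pass from one class to another only by a jump. By the L\'evy system this has probability zero. So $p_D(t,x,y)=0$ if $x,y$ lie in different classes. If they lie in the same class, apply Proposition \ref{P:upper} with $K=N_1$, and absorb its last term by Lemma \ref{L:poly}. This gives both upper bounds.

For large times, let $V$ be a class and $t_1:=T\wedge t_0$. Lemmas \ref{L:q} and \ref{L:poly} and Proposition \ref{P:lower} give $p_D(t_1,x,y)\asymp\Psi_{t_1}(x)\Psi_{t_1}(y)$ on $V\times V$. The killed semigroup on $L^2(V)$ is compact, so it has a non-negative ground state $\varphi$, with eigenvalue $e^{-\lambda_Vt}$ at time $t$. Here $\lambda_V>0$, because $\E_x\tau_D$ is bounded. The eigenvalue equation shows that $\varphi\asymp\Psi_{t_1}\asymp\Psi_{t_0}$ on $V$. Thus $p_D(t_1,x,y)\asymp\varphi(x)\varphi(y)$. Now apply the semigroup at time $t-t_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:3}]
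(i) Rescale so that $t=1$. Then $p^\mu(1,\cdot)=e^{-\bar\nu(\R^d)}\sum_n\bar\nu^{*n}*g/n!$, where $g$ is the density of the stable process with its jumps larger than $1$ removed. The Fourier transform of $g$ is positive and integrable, so $g$ is continuous and $g(0)>0$. Lemma \ref{L:nu}(i), with radius $(1+|w|)/b_0$, gives
\[
\bar\nu^{*2d}*g(w)\ge c(1+|w|)^{-2d\alpha-d}\ge ce^{-\gamma|w|}.
\]
Hence $\bar\nu^{*n}*e^{-\gamma|\cdot|}\le Cp^\mu(1,\cdot)$ for $n\le d$. Apply \eqref{e:M2}.

(ii) The process $(X_{2t})$ has coefficient $2a$ and survival probability $\Psi_{2t}\asymp\Psi_t$. So its kernels \eqref{e:H} lie between $C^{-n-1}H_n$ and $C^{n+1}H_n$. Apply the upper bound of Theorem \ref{T:1} or \ref{T:2} to one process and Proposition \ref{P:lower} to the other. For $t$ bounded away from zero, use Theorem \ref{T:2}(ii).

(iii) By Theorem \ref{T:1}(ii), $H_n'\le C^{n+1}H_n$ for small $t$, and we argue as in (ii). For the remaining $t\le1$, use Theorem \ref{T:2}(ii), noting that each class for $\mu'$ is contained in a class for $\mu$. Integration in $t$ gives the bound for the Green functions.
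\end{proof}

\section{Examples}\label{S:6}

In this section $X=(X^{(1)},X^{(2)},X^{(3)})$ is the rectilinear process in $\R^3$. We write $g_t(w)\asymp t^{-1/\alpha}\wedge t|w|^{-1-\alpha}$ for the density of one coordinate.

\begin{proof}[Proof of Theorem \ref{T:4}(i)]
Let $D:=D_1\cup D_2$, where $D_1,D_2$ are smooth domains of diameter less than $1$, chosen as follows. The domain $D_1$ is contained in $\{w^{(3)}>0\}$ and coincides with this set near $0$. The domain $D_2$ is contained in $\{w^{(3)}<(w^{(2)})^2\}$ and coincides with this set near $(3,0,0)$. A jump from $w\in D_1$ into $D_2$ is parallel to the first axis, and it requires $0<w^{(3)}<(w^{(2)})^2$. Both of its endpoints are then within $(w^{(2)})^2$ of $\partial D$.

Fix a small $\eps>0$, and let $r=t^{1/\alpha}\to0$. Put
\[
x:=(0,\sqrt{\eps r},r),\qquad x':=(0,\sqrt{\eps r},\eps r/2),\qquad y:=(3,\sqrt{\eps r},-r/2).
\]
Then $\Psi_t(x)\asymp1\asymp\Psi_t(y)$ and $\Psi_t(x')\asymp\eps^{\alpha/2}$. The constants below do not depend on $\eps$.

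To bound $p_D(t,x,y)$, use \eqref{e:duh} with $s=1$, Corollary \ref{C:3}(i) and Theorem \ref{T:1}(ii). Integrate out the first coordinates, and substitute $w^{(2)}=\sqrt{\eps r}+ru$ and $w^{(3)}=rv$. With $h_r(u):=(\sqrt\eps+\sqrt r\,u)^2$, this gives
\[
p_D(t,x,y)\le\frac{Ct}{r^2}\int_0^1\!\iint_{\{0<v<h_r(u)\}}\frac{(1\wedge h_r(u))^\alpha}{\sqrt{\sigma(1-\sigma)}}\,g_\sigma(u)\,g_{1-\sigma}(u)\,g_\sigma(v-1)\,g_{1-\sigma}(v+\tfrac12)\,du\,dv\,d\sigma .
\]
By the Chapman--Kolmogorov identity, dominated convergence applies as $r\to0$. Since $h_r\to\eps$, we get $p_D(t,x,y)\le C\eps^{1+\alpha}tr^{-2}$ for small $r$.

In $H_1(t,x',y)$, keep $s_0<(\eps r/8)^\alpha$ and the jumps along the first axis that land at points $w$ with $|w^{(1)}-3|<r/8$. The kernel $k_{s_0}(x',\cdot)$ has mass at least $c$. For small $r$, the landing points satisfy $\delta_D(w)\ge\eps r/4$ and $|w-y|<7r/8<s_1^{1/\alpha}$. Hence
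\[
p_D(t,x',y)\ge cH_1(t,x',y)\ge c\,(\eps r)^\alpha\cdot r\cdot r^{-3}\eps^{\alpha/2}=c\,\eps^{3\alpha/2}\,tr^{-2}.
\]
The ratio in the theorem is therefore at least $c/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:4}(ii)]
We cut a sequence of tiny staircases into a flat piece of boundary. Crossing the $n$-th one will take about $n$ jumps. Constants do not depend on $n$.

\smallskip
\textbf{Step 1. The domain.} For large $n$, let $L:=2^{2^n}$, $\lambda:=L^{-1/10}$ and $L_i:=L^{2^{n-i}}$ for $0\le i\le n$. Let $I_i:=[L_i,2L_i]$ for $i\le n$, and $I_{n+1}=I_{n+2}:=\{0\}$. For $0\le i\le n+1$, put $\Sigma_i:=I_i\times I_{i+1}$ if $i$ is even, and $\Sigma_i:=I_{i+1}\times I_i$ if $i$ is odd. Let $\Sigma:=\bigcup_i\Sigma_i$. Let $\phi_n$ be a mollification, at radius $1$, of the function $\lambda(\dist(\cdot,\Sigma)\wedge L_0)-4$ on $\R^2$. The two functions differ by at most $1$.

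Put $r_n:=8^{-n}/L_0$, $o_n:=(2^{-n},2^{-n})$ and
\[
\Phi_n(w):=r_n\big[\phi_n((w-o_n)/r_n)-(\lambda L_0-4)\big]\le0 .
\]
The function $\Phi_n$ is supported in the square of half-side $4\cdot8^{-n}$ centered at $o_n$. These squares have disjoint projections on both axes. Moreover $|\nabla\Phi_n|\le\lambda$ and $|\nabla^2\Phi_n|\le C\lambda/r_n$. Since $\log(1/r_n)\le C4^n$, we have $\sum_n\lambda\log(1/r_n)<\infty$. So $\Phi:=\sum_n\Phi_n$, summed over large $n$, has a Dini continuous gradient.

Take a bounded smooth domain $D_0\subset\{w^{(3)}>0\}$ that contains $(-1,1)^2\times(0,1)$, and let
\[
D:=D_0\cup\big\{w:\ \Phi(w^{(1)},w^{(2)})<w^{(3)}\le0\big\}.
\]
This is a bounded $C^{1,\mathrm{Dini}}$ domain.

Now translate and dilate by $1/r_n$, so that near the $n$-th staircase the domain becomes $\{w^{(3)}>\phi_n(w^{(1)},w^{(2)})\}$. Let $f(\tau)$ be the Dirichlet heat kernel of the rescaled domain at time $\tau$, between $x:=(L_0,L_1,0)$ and $y:=0$. Put
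\[
\Lambda:=(L_0L_1)^{-1}\prod_{i=0}^nL_i^{-\alpha}.
\]

\smallskip
\textbf{Step 2. Lower bound.} Consider the chains of $n+1$ horizontal jumps that visit $\Sigma_1,\dots,\Sigma_{n+1}$ in turn. Thus, for $0\le i\le n$, one coordinate moves from $I_i$ to $I_{i+2}$. In the last two jumps allow an error $\rho_{n+1}/2$. All vertices are at distance more than $2$ from the boundary. These chains have measure at least
\[
c^n\prod_{i=0}^nL_i^{-1-\alpha}\prod_{i=2}^nL_i=c^n\Lambda .
\]
By Lemma \ref{L:Hlow}, Proposition \ref{P:lower} and scaling,
\begin{equation}\label{e:exlow}
f(1)\ge c^n\,n^{-n}\,\Lambda .
\end{equation}

\smallskip
\textbf{Step 3. Upper bound.} Let $\tau\le1$ and $\eps<1/2$. We estimate the probability that $X$, started at $x$, survives until $\tau$ and ends in $[-\eps,\eps]^3$. Let $Y:=\sup_{\sigma\le\tau}X^{(3)}_\sigma$ and $h_j:=\lambda L_j/20$.

Suppose that $X$ survives and $Y\le h_j$, where $2\le j\le n$. Then $X$ stays below the flat part of the boundary. It cannot jump to another staircase, because the projections are disjoint. So $(X^{(1)},X^{(2)})$ stays within $L_j/10$ of $\Sigma$. Put $W_i:=[L_i/2,3L_i]$ for $i\le j$, and $W_{j+1}=W_{j+2}:=[-L_j/5,L_j/5]$. Form the rectangles $\Sigma_0',\dots,\Sigma_{j+1}'$ from the $W_i$ as the $\Sigma_i$ were formed from the $I_i$. The pair $(X^{(1)},X^{(2)})$ stays in their union, starts in the first and ends in the last. The rectangles are disjoint and compact, and a line parallel to an axis meets two of them only if they are consecutive.

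Hence the following event $A_j$ occurs. By time $\tau$, $X^{(1)}$ visits in order the intervals $W_i$ with $i\le j$ even, $X^{(2)}$ does the same for $i\le j$ odd, and both end in $[-\eps,\eps]$. For $j=1$, let $A_1$ be the condition on the endpoints alone.

Let $i\le j-2$, $w\in W_i$ and $p\ge1$. Let $S$ be the hitting time of $W_{i+2}$ by one coordinate started at $w$, and let $W'$ be the $1$-neighborhood of $W_{i+2}$. By the strong Markov property,
\[
\frac cp\,\E_we^{-pS}\le\int_0^\infty e^{-p\sigma}\int_{W'}g_\sigma(v-w)\,dv\,d\sigma\le\frac C{p^2}\,L_i^{-1-\alpha}L_{i+2}.
\]
Take $p=n/\tau$, and apply Chebyshev's inequality to the sum of the successive hitting times in each coordinate. From the last interval $W_i$, $i\in\{j-1,j\}$, the probability of ending in $[-\eps,\eps]$ is at most $C\eps L_i^{-1-\alpha}$. For $1\le j\le n$ we obtain
\[
\P_x(A_j)\le C^n\eps^2\,(\tau/n)^{j-1}\,\Lambda\prod_{j<i\le n}L_i^\alpha .
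\]
For $j<n$ the last product is at most $L_{j+1}^{2\alpha}$.

The third coordinate is independent of $A_j$. By L\'evy's maximal inequality and the strong Markov property, for $h\ge1$,
\[
\P_x\big(Y>h,\ |X_\tau^{(3)}|\le\eps\big)\le C\eps h^{-1-2\alpha}.
\]
Also $\P_x(|X_\tau^{(3)}|\le\eps)\le C\eps\tau^{-1/\alpha}$. Split according to the events $\{Y\le h_n\}$, $\{h_{j+1}<Y\le h_j\}$ for $2\le j<n$, and $\{Y>h_2\}$. Note that $L_{j+1}^{2\alpha}h_{j+1}^{-1-2\alpha}\le C\lambda^{-5}/L=CL^{-1/2}$. Dividing by $\eps^3$ and letting $\eps\to0$, we get
\begin{equation}\label{e:exup}
f(\tau)\le C^n\Lambda\big(n^{-n}\tau^{n-1-1/\alpha}+L^{-1/2}\big),
\end{equation}
with $C$ independent of $n$ and $\tau$.

\smallskip
\textbf{Step 4. Conclusion.} Fix $\tau=2^{-l}$ with $C\tau\le c/4$, where $c$ and $C$ are the constants in \eqref{e:exlow} and \eqref{e:exup}. Since $L=2^{2^n}$, the term $L^{-1/2}$ is negligible, and $f(1)\ge2^nf(\tau)$ for large $n$. So $f(2\sigma)\ge2^{n/l}f(\sigma)$ for some $\sigma\in[\tau,1/2]$. Scale back to $D$, with $t_n:=\sigma r_n^\alpha$. As $\log(1/t_n)\le C4^n$, we have $2^{n/l}\ge(\log(1/t_n))^{1/(3l)}$ for large $n$.
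\end{proof}

\end{document}
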